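\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\title{A six-term functional equation on curves of genus two.\\
Applications to exceptional webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract:} {\small We find an analogue of Abel's five-term equation on
every curve of genus two with real multiplication by the golden ratio. It has
six terms, and we determine all the local holomorphic solutions of the
associated equation in six unknown functions. This gives a two-parameter family
of non-linearisable planar webs of maximal rank. They live on surfaces of
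general type, and their abelian relations have no singularities at all. Among
webs built from double covers in the same way, they are the only ones besides
the webs of plane quartics. Finally, the six-term equation characterises a
genus two version of the Bloch--Wigner dilogarithm.}
\end{quote}

\section{Introduction}

The recurrence $x_{j-1}x_{j+1}=1-x_j$ has period five, and along it the
Bloch--Wigner dilogarithm satisfies Abel's equation
$$D(x_1)+D(x_2)+D(x_3)+D(x_4)+D(x_5)=0 .$$
The level curves of the $x_j$ form Bol's web. This web is \emph{exceptional}:
it has maximal rank and is not linearisable. Chern and Griffiths \cite{CG}
asked for the classification of such webs. The next examples came from Kummer's
equation for the trilogarithm (Pirio \cite{Pi} and, independently, Robert). Many
others have followed \cite{PT,MPP,PP1}, most recently in \cite{FMP}. In all of
them the abelian relations are written with elementary functions,
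polylogarithms, or elliptic functions and their integrals. So they belong to
curves of genus $0$ or $1$. Which functions can occur in general is a standing
question \cite[\S6.2.1]{PP2}; for webs on projective surfaces they are known to
be Liouvillian \cite{FP}. We show here that genus two occurs.

Let $C$ be a smooth complex projective curve of genus two, $K$ its canonical
class and $J={\rm Pic}^0(C)$. We assume that $J$ has an endomorphism $\psi$,
invariant under the Rosati involution, such that
$$\psi^2+\psi=1 .$$
These curves depend on two moduli: they fill a dense open part of the Humbert
surface of discriminant $5$ (\cite{Hu}, \cite[ch.~IX]{vdG}). An example is
$y^2=x^5+1$, with $\psi=\sigma+\sigma^{-1}$ for $\sigma$ of order five.

Starting from two general points $U_0,U_1$ of $C$, consider the recurrence
$$U_{j-1}+U_{j+1}-K=\psi\,(U_0+U_j-K)\qquad\text{in } J. \eqno(\mathcal R)$$
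The first step determines the unordered pair of neighbours of $U_1$. Once one of
them has been chosen as $U_2$, the rest is determined. Here $U_0$ is a fixed
centre and not a term of the sequence. We will see that the sequence has period
five, so that $j$ runs cyclically through $1,\dots,5$. The points
$U_0,\dots,U_5$ are then six morphisms $X\to C$, where $X$ is a double cover of
$C\times C$. Their level curves form a 6-web $\W=\W(C,\psi)$, and we study the
equation
$$F_0(U_0)+F_1(U_1)+\dots+F_5(U_5)=0. \eqno(\mathcal E)$$
Let $X^*$ be the set of smooth points of $X$ where $dU_i\wedge dU_j\neq0$ for
all $i\neq j$. Modulo constants, the holomorphic solutions of $(\mathcal E)$ at
$p\in X^*$ form the space of \emph{abelian relations}
$$\A=\A_p=\Big\{(\alpha_i)\in\prod_{i=0}^5\Omega^1_{C,U_i(p)}\ \Big|\
\sum_i U_i^*\alpha_i=0\Big\},\qquad \alpha_i=dF_i .$$
Its dimension is the rank of $\W$, which is at most $10$. Finally, let
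$\omega,\omega'$ be a basis of holomorphic 1-forms on $C$ made of eigenforms of
$\psi$.

\begin{theo}
\begin{enumerate}
\item The web $\W$ has rank $10$ and is not linearisable. The components of its
abelian relations extend holomorphically to the universal cover of $C$.
\item The germ of $\W$ at any point of $X^*$ determines $C$. None of the subwebs
of $\W$ with $3$, $4$ or $5$ foliations has maximal rank.
\item There is a unique smooth function $G:C\to\CC$ such that
$\partial\bar\partial G=\omega\wedge\overline{\omega'}$ and
$$G(U_0)+G(U_1)+G(U_2)+G(U_3)+G(U_4)+G(U_5)=0\quad\text{on }X. \eqno(\mathcal G)$$
Every integrable solution of $(\mathcal G)$ is a linear combination of $G$ and
$\overline G$.
\end{enumerate}
\end{theo}

In part 2 we prove the periodicity and give a basis of $\A$. In part 3.1 we draw
the consequences for webs. We also prove there that, in a natural class of webs
on compact surfaces, ours are the only exceptional ones (Proposition
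\ref{unique}). The general classification problem remains open. Part 3.2 is
devoted to $G$.

\medskip
{\bf Remarks:} {\bf 1.} The link between $\sqrt5$, genus two and Poncelet
pentagons is due to Humbert \cite{Hu}; see also \cite{Me}. The fibres of $U_0$
are curves with a dihedral group of order $10$, whose quotient by a reflection is
the fixed curve $C$. Families of this kind were found by Albano and Pirola
\cite{AP}. What we add is a symmetry exchanging the base of such a family with
the five quotients. The functional equation comes from this symmetry.

{\bf 2.} Potentials such as $G$ exist on every curve of genus at least two. They
are among the Green function convolutions from which higher genus polylogarithms
are built in \cite{DHS}. Identities valid on all curves are studied in
\cite{DS}. Equation $(\mathcal G)$ is of a different kind, since it requires the
real multiplication.

\section{Explicit resolution of $(\mathcal E)$ in the holomorphic case}

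Put $\lambda=\frac{\sqrt5-1}2$ and $\lambda'=-\frac{\sqrt5+1}2$, so that
$\lambda+\lambda'=\lambda\lambda'=-1$. The action of $\psi$ on
$H^1(J,\CC)=H^1(C,\CC)$ is rational, preserves the Hodge decomposition, and is
self-adjoint for the cup product. Its eigenspaces for $\lambda$ and $\lambda'$
are therefore two orthogonal planes
$$V=\langle\omega,\overline\omega\rangle,\qquad
V'=\langle\omega',\overline{\omega'}\rangle .$$
In particular $\Tr\psi=-2$ and $\Tr\psi^2=6$ on $H^1$.

We use two standard formulas \cite[ch.~5 and 11]{BL}. In both, $\dagger$ is the
Rosati involution and traces are taken on $H^1$. First, if $\Theta$ is the
principal polarisation, then
$\Theta\cdot\alpha^*\Theta=\frac12\Tr(\alpha^\dagger\alpha)$. Second, if two
divisors on $C\times C$ have bidegrees $(d_1,e_1)$, $(d_2,e_2)$ and induce
$\alpha_1,\alpha_2$ on $J$, then their intersection number is
\begin{equation}\label{corr}
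d_1e_2+d_2e_1-\Tr(\alpha_1^\dagger\alpha_2).
\end{equation}
Transposing a divisor replaces $\alpha$ by $\alpha^\dagger$.

\subsection{The inner functions}

The map $\Sym^2C\to J$, $D\mapsto D-K$, is the blow-up of the origin, with
exceptional curve $E=|K|$. Since $\psi(\psi+1)=1$, the endomorphism $\psi$ is an
automorphism of $J$. It lifts to an automorphism $\Psi$ of $\Sym^2C$. The curve
$C_a=\{a+b\mid b\in C\}$ has class $\Theta-E$, and
$\Theta\cdot\psi^*\Theta=3$. Hence, for all $a,c\in C$,
\begin{equation}\label{two}
C_a\cdot C_c=1,\qquad \Psi(C_a)\cdot C_c=2 .
\end{equation}
We define
$$X=\{(a,b,c)\in C^3\mid c\le\Psi(a+b)\},$$
as the pull-back of the universal divisor of $\Sym^2C\times C$. It is a finite
flat double cover of $C\times C$ by $(a,b)$, with involution
$$s(a,b,c)=(a,b,\Psi(a+b)-c).$$
The symmetry of $X$ in $a$ and $b$ is obvious. The main point is that $c$ plays
the same role.

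\begin{prop}\label{sym}
The surface $X$ is integral, normal, and invariant under all permutations of the
three coordinates. It is smooth if neither $\omega$ nor $\omega'$ has a double
zero.
\end{prop}

\begin{proof}
Let $Z_a\subset C\times C$ be the fibre of $X$ over $a$, with coordinates
$(b,c)$. By (\ref{two}) it has bidegree $(2,2)$, and by construction it induces
$\psi$ on $J$. It contains no curve $\{b\}\times C$. It contains no curve
$C\times\{c\}$ either, since $\Psi(C_a)\ne C_c$ by (\ref{two}). So if $Z_a$ is
not integral, it is the sum of the graphs of two automorphisms of $C$. There are
finitely many such sums, and $a\mapsto Z_a$ is injective. Hence $Z_a$ is
integral for all but finitely many $a$. As $X$ is finite and flat over
$C\times C$, it is integral too.

Take $Z_a$ integral. Let $Z_a^t$ be its transpose and $\Delta$ the diagonal.
Formula (\ref{corr}) gives
$$Z_a\cdot Z_a^t=8-\Tr\psi^2=2,\qquad Z_a\cdot\Delta=4-\Tr\psi=6 .$$
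Transposition is the identity on $\Delta$. So the scheme $Z_a\cap\Delta$, of
length $6$, is contained in $Z_a\cap Z_a^t$. If the integral curves $Z_a$ and
$Z_a^t$ were distinct, their intersection would have length $2$. Thus
$Z_a=Z_a^t$, and $X$ is symmetric in $b$ and $c$.

Fix a Weierstrass point $w$ and write $[a]=a-w\in J$. At a singular point
$(a,b,c)$ of $X$, none of the three projections to $C\times C$ is \'etale. So
$\Psi(a+b)=2c$, and likewise after permuting $a,b,c$. Subtracting two of these
equations gives $(2+\psi)([b]-[c])=0$. As $2+\psi=\psi^{-2}$ is invertible, we
get $a=b=c$. Then $2(1-\psi)[a]=0$, and $1-\psi=\psi^2$ is invertible. Hence
$2a$ is a point of $E$ fixed by $\Psi$. The fixed points of $\Psi$ on
$E=\mathbb P(T_0J)$ are the divisors of $\omega$ and $\omega'$. This proves the
last assertion, and shows that $X$ always has at most two singular points. A
surface with isolated singularities in a smooth threefold is normal.
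\end{proof}

By Proposition \ref{sym}, $X$ has the automorphisms
$$\rho(a,b,c)=s(a,c,b),\qquad \tau(a,b,c)=(b,a,c).$$
Put $U_0=a$ and $U_j=b\circ\rho^{\,j-1}$ for $j\geq1$. Then $U_2=c$, and
$U_{j-1}+U_{j+1}=\Psi(U_0+U_j)$ for $j\geq 2$. With $x_j=[U_j]$, this is the
linear recurrence $x_{j+1}=\psi(x_0+x_j)-x_{j-1}$. Using $\psi^2=1-\psi$, we find
\begin{equation}\label{table}
\begin{aligned}
x_3&=\psi x_0-x_1+\psi x_2,\\
x_4&=x_0-\psi x_1-\psi x_2,\\
x_5&=\psi x_0+\psi x_1-x_2,
\end{aligned}
\end{equation}
and then $x_6=x_1$, $x_7=x_2$. Since $C$ embeds in $J$, the recurrence
$(\mathcal R)$ has period five.

Let $\iota$ be the hyperelliptic involution, so that $[\iota a]=-[a]$. By
(\ref{table}), composition with our three automorphisms transforms
$(U_0,\dots,U_5)$ into
\begin{equation}\label{perm}
\begin{aligned}
\rho&:\ (U_0,U_2,U_3,U_4,U_5,U_1),\\
s&:\ (U_0,U_1,U_5,U_4,U_3,U_2),\\
\tau&:\ (U_1,U_0,U_2,\iota U_4,\iota U_3,U_5).
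\end{aligned}
\end{equation}
The group they generate permutes the six fibrations. It is transitive on the
fifteen pairs, because $\tau$ sends $\{0,2\}$ to $\{1,2\}$ and $\{0,3\}$ to
$\{1,4\}$. So every $(U_i,U_j):X\to C\times C$ with $i\ne j$ is finite of degree
two, and $\W$ is indeed a 6-web. One can picture the twelve maps $U_i$,
$\iota U_i$ as the vertices of an icosahedron.

\subsection{A basis of solutions}

Let $M$ be the matrix of (\ref{table}) with $\psi$ replaced by $\lambda$:
$$M=\begin{pmatrix}\lambda&-1&\lambda\\ 1&-\lambda&-\lambda\\
\lambda&\lambda&-1\end{pmatrix}.$$
Let $M'$ be the same matrix with $\lambda'$. Let $L,L'\subset\CC^6$ be the graphs
of $M$ and $M'$, with coordinates numbered from $0$ to $5$. Both spaces are
stable under complex conjugation.

\begin{lemm}\label{lin}
The following hold, as do the statements with $L$ and $L'$ exchanged.
\begin{enumerate}
\item[(a)] $L'$ is the orthogonal of $L$ for the form $\sum t_it'_i$.
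\item[(b)] Any three coordinates are linearly independent on $L'$.
\item[(c)] A diagonal matrix mapping $L'$ into $L'$ is scalar. A diagonal matrix
mapping $L'$ into $L$ is zero.
\end{enumerate}
\end{lemm}

\begin{proof}
The diagonal entries of ${}^tMM'$ equal $1+2\lambda\lambda'=-1$. The others
equal $\lambda\lambda'-\lambda-\lambda'=0$. This is (a). The entries of $M'$ and
of $M'^{-1}=-{}^tM$ are non-zero. So all the minors of $M'$ are non-zero, which
is (b).

By (b), each set of four indices is the exact support of a vector of $L'$,
unique up to a scalar. A diagonal matrix preserving $L'$ is therefore constant on
every such set, hence scalar. If ${\rm diag}(q_i)$ maps $L'$ into $L$, then by (a)
$${\rm diag}(q_0,q_1,q_2)+{}^tM'\,{\rm diag}(q_3,q_4,q_5)\,M'=0 .$$
The off-diagonal entries give $q_k=\lambda'(q_3+q_4+q_5)$ for $k=3,4,5$. As
$3\lambda'\neq1$, all the $q_i$ vanish.
\end{proof}

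By (\ref{table}), the vector of 1-forms $(U_i^*\omega)_i$ takes its values in
$L$. For the same reason,
\begin{equation}\label{per}
\Big(\int_\gamma U_i^*\xi\Big)_i\in L\qquad
\text{for every class $\xi\in V$ and every loop $\gamma$ in $X$.}
\end{equation}
The same holds for $\omega'$, $V'$ and $L'$. We now fix $p\in X^*$ and construct
ten abelian relations.

\medskip\noindent
{\bf Six relations between abelian integrals.} By Lemma \ref{lin}(a), $\A$
contains the six-dimensional space
$$\A^1=\big\{(t'_i\,\omega+t_i\,\omega')_i\ \big|\ t'\in L',\ t\in L\big\}.$$

\noindent
{\bf Two relations between iterated integrals of $\omega$ and $\omega'$.} Let
$z_i,z'_i$ be the primitives of $\omega,\omega'$ which vanish at $U_i(p)$. The
vector $(z_i\circ U_i)_i$ takes its values in $L$, and $(z'_i\circ U_i)_i$ takes
its values in $L'$. By Lemma \ref{lin}(a) again, $\A$ contains
$${\bf F}_7=(z_i\,\omega')_i,\qquad {\bf F}_8=(z'_i\,\omega)_i .$$

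\noindent
{\bf Two relations involving integrals of the second kind.} Choose a class in
$V$ which is not a multiple of $\omega$. Represent it by a meromorphic form
$\eta$ whose only pole is $w$, and let $\zeta$ be a primitive of $\eta$. The
polar part of $\zeta\omega'$ at $w$ does not depend on the branch of $\zeta$. By
the bilinear relations, its residue is a multiple of the cup product of $\eta$
and $\omega'$, which is zero because $V\perp V'$. So there is a meromorphic form
$\theta$ on $C$, with no pole except $w$, such that every branch of
$$\beta=\zeta\,\omega'+\theta$$
is holomorphic everywhere. Two branches differ by a multiple of $\omega'$.
Exchanging $V$ and $V'$, we get $\beta'=\zeta'\omega+\theta'$, with
$d\zeta'=\eta'$.

\begin{lemm}\label{second}
Let $\beta_i$ be a branch of $\beta$ at $U_i(p)$. There are holomorphic forms
$\gamma_i$ on $C$ such that ${\bf F}_9=(\beta_i-\gamma_i)_i$ belongs to $\A$. In
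the same way $\beta'$ gives an element ${\bf F}_{10}$ of $\A$.
\end{lemm}

\begin{proof}
Let $N=\sum_iU_i^*H^0(C,K)$. We must show that $\alpha=\sum U_i^*\beta_i$ lies
in $N$. This germ continues holomorphically along every path in the smooth locus
of $X$. Along a loop $\gamma$ it increases by
$$\sum_i\Big(\int_\gamma U_i^*[\eta]\Big)\,U_i^*\omega',$$
which is zero by (\ref{per}) and Lemma \ref{lin}(a). So $\alpha$ is a
single-valued holomorphic form on the smooth locus.

Near any point, $\alpha$ is a sum of pull-backs of branches of $\beta$ by the six
maps $U_i$. By (\ref{perm}), $s$ permutes these maps. So $s^*\alpha$ is a sum of
the same kind, and $\alpha-s^*\alpha\in N$.

The form $\alpha+s^*\alpha$ is invariant under $s$. Hence it is the pull-back by
$(U_0,U_1)$ of a form on $C\times C$ which is holomorphic outside a finite set.
Indeed, at a smooth point of the branch curve, the invariant 1-forms of
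$(x,y)\mapsto(x,-y)$ are generated by $dx$ and $d(y^2)$. By Hartogs' theorem the
form is holomorphic on all of $C\times C$, so it is a sum of forms coming from
the two factors. Thus $\alpha+s^*\alpha\in N$, and $\alpha\in N$.
\end{proof}

\begin{prop}\label{basis}
We have $\A=\A^1\oplus\langle{\bf F}_7,{\bf F}_8,{\bf F}_9,{\bf F}_{10}\rangle$,
and $\dim\A=10$. Each component of an element of $\A$ continues holomorphically
along every path in $C$. An element of $\A$ with a zero component lies in $\A^1$.
\end{prop}

\begin{proof}
Suppose that the $i$-th component of
$a{\bf F}_7+a'{\bf F}_8+b{\bf F}_9+b'{\bf F}_{10}$ is the germ of a global
holomorphic form on $C$. Its variation along a loop $\gamma$ of $C$ is then zero:
$$\Big(\int_\gamma a\omega+b\eta\Big)\omega'
+\Big(\int_\gamma a'\omega'+b'\eta'\Big)\omega=0 .$$
So the classes of $a\omega+b\eta$ and $a'\omega'+b'\eta'$ vanish, and
$a=b=a'=b'=0$. Hence ${\bf F}_7,\dots,{\bf F}_{10}$ are independent modulo
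$\A^1$. By Bol's bound \cite{BB}, a planar $d$-web has rank at most
$(d-1)(d-2)/2$, which is $10$ for $d=6$. So we have found the whole of $\A$. The
second assertion holds by construction. The third follows from the computation
just made.
\end{proof}

\section{Applications}

We refer to \cite{BB,PP2} for the basic notions of web geometry.

\subsection{Applications to web theory}

We use the converse of Abel's theorem, due to Lie and Darboux (see \cite{BB} and
\cite[ch.~4]{PP2}): if a web of straight lines has an abelian relation with no
zero component, then it is dual to a plane algebraic curve, and so it has maximal
rank.

\begin{prop}\label{exc}
The web $\W$ is exceptional. Its subwebs with $3$, $4$ and $5$ foliations have
ranks $0$, $2$ and $4$ respectively, while the maximal values are $1$, $3$ and
$6$. No subweb with four foliations is linearisable.
\end{prop}

\begin{proof}
By Proposition \ref{basis}, the abelian relations of a proper subweb lie in
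$\A^1\simeq L'\oplus L$. Lemma \ref{lin}(b) then gives the ranks. A 4-subweb has
non-zero abelian relations, and these have four non-zero components, since
3-subwebs have rank $0$. If it were linearisable, it would have rank $3$ instead
of $2$. In particular $\W$ is not linearisable.
\end{proof}

\begin{prop}\label{torelli}
If a germ of $\W(C,\psi)$ is equivalent to a germ of
$\W(\widetilde C,\widetilde\psi)$, then $C\simeq\widetilde C$. Moreover $\W$ has
no non-zero germ of infinitesimal automorphism on $X^*$.
\end{prop}

\begin{proof}
The subspace $\A^1$ is intrinsic: it is spanned by the abelian relations which
have a zero component. The $i$-th components of its elements fill $H^0(C,K)$.
So an equivalence induces, on the local space of leaves of $U_i$, a germ of
biholomorphism $h$ from $C$ to $\widetilde C$ which matches the global
holomorphic forms. For any basis $\omega_1,\omega_2$ of these forms, the
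functions $x=\omega_2/\omega_1$ and $y=dx/\omega_1$ generate the function field.
Thus $h$ identifies the two function fields and extends to an isomorphism.

Apply this to a local flow preserving $\W$. Since ${\rm Aut}(C)$ is finite, the
flow preserves every $U_i$. So it is trivial.
\end{proof}

This proves the first two parts of the Theorem, and shows that our webs have two
moduli.

\medskip
{\bf Remarks:} {\bf 1.} Bol's web and the exceptional webs of
\cite{Pi,PT,MPP,PP1,FMP} all have a proper subweb of maximal rank with at least
three foliations. So none of them is equivalent to $\W$.

{\bf 2.} The surface $X$ is finite over $C\times C$. Hence it is of general type
and contains no rational curve. The pairs $(C,\psi)$ for which an eigenform has a
double zero depend on only one modulus \cite{Mc}, so $X$ is smooth in general.
In that case
$$c_1^2(X)=60,\qquad c_2(X)=24 .$$
Indeed, the curve $\delta=\{2a\mid a\in C\}$ in $\Sym^2C$ has class $4\Theta-6E$,
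and the branch curve $B\subset C\times C$ is the pull-back of
$\Psi^{-1}(\delta)$. The canonical class $\kappa$ of $C\times C$ is numerically
the pull-back of $2(\Theta-E)$. So $\kappa^2=8$, $\kappa B=24$ and $B^2=-8$. It
remains to apply $c_1^2(X)=2(\kappa+B/2)^2$ and $c_2(X)=8+\kappa B+B^2$.

\medskip
Our construction has a classical model. On a smooth plane quartic,
$D\mapsto K-D$ is an automorphism of $\Sym^2C$. Used in place of $\Psi$, it gives
the surface of ordered collinear quadruples, which carries the algebraic 4-web of
the quartic. In both cases any two fibrations define a double cover, and its
involution moves every other fibration; for $X$ this is (\ref{perm}). There is no
third example.

\begin{prop}\label{unique}
Let $Y$ be a smooth connected projective surface. Let $u_i:Y\to C_i$, for
$1\le i\le d$ and $d\geq3$, be morphisms with connected fibres onto curves of
genus at least two. Suppose that each $(u_i,u_j)$, $i\neq j$, is finite of degree
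two, and that its involution $s_{ij}$ permutes the other $d-2$ fibrations without
fixing any of them. Then, after suitable identifications of the $C_i$, one of
the following holds:
\begin{itemize}
\item $d=4$, and $u_1+u_2+u_3+u_4$ runs through the line sections of a smooth
plane quartic;
\item $d=6$, and $Y$ with its fibrations is a surface $X$ with its web
$\W(C,\psi)$.
\end{itemize}
\end{prop}

\begin{proof}
Clearly $d$ is even. On the indices other than $i$, the involution $s_{ij}$ has
the single fixed point $j$. So the orbit of $j$ under
$\langle s_{ij},s_{il}\rangle$ has odd cardinality, and must contain $l$. Hence
the $s_{ij}$ generate a group which is transitive on the fibrations. All the
$C_i$ therefore have the same genus $g$; put $k=2g-2$. Let $f_i$ be the class of
a fibre of $u_i$. Then $f_if_j=2$ for $i\ne j$. The number $m=K_Yf_i$ does not
depend on $i$, and it is even by adjunction.

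Number the fibrations so that $s_{12}$ exchanges the third and the fourth.
Identify $C_4$ with $C_3$ so that $u_4=u_3\circ s_{12}$. The ramification divisor
$T$ of $(u_1,u_2)$ is reduced, and
$$K_Y\equiv k(f_1+f_2)+T .$$
We have $T\neq0$, for otherwise $m=K_Yf_1=2k$ and $m=K_Yf_3=4k$. Since $s_{12}$
fixes $T$ pointwise, $T\le T':=(u_3,u_4)^*\Delta$. Every component of $T'$ meets
$f_3$ positively, and $T'f_3=2$. As $Tf_3=m-4k$ is even, we get $T=T'$. Thus
$m=4k+2$ and $T^2=2\Delta^2=-2k$. Expanding $T^2=(K_Y-kf_1-kf_2)^2$ gives
$K_Y^2=6k(2k+1)$. The Hodge index theorem, applied to $K_Y$ and $\sum f_i$, now
reads
$$d^2(4k+2)^2\ \geq\ 6k(2k+1)\cdot2d(d-1),$$
that is, $k(d-3)\le d$. So $(g,d)$ is $(3,4)$, $(2,4)$ or $(2,6)$.

Since $s_{12}$ preserves the pair $\{3,4\}$, it commutes with $s_{34}$. So
$s_{34}$ preserves $\{1,2\}$, and it exchanges these two fibrations. Identify
$C_2$ with $C_1$ so that $u_2=u_1\circ s_{34}$. The quotient of $Y$ by the group
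$\langle s_{12},s_{34}\rangle$, of order four, is both $\Sym^2C_1$ and
$\Sym^2C_3$. This gives an isomorphism $\Phi$ between them such that
$\Phi(u_1+u_2)=u_3+u_4$. From $(f_1+f_2)(f_3+f_4)=8$ we get, with the notation of
(\ref{two}),
\begin{equation}\label{phi}
\Phi(C_a)\cdot C_c=2\qquad(a\in C_1,\ c\in C_3).
\end{equation}
In particular $\Phi$ does not come from an isomorphism of curves.

Suppose $g=3$. By the Albanese property, $\Phi$ induces an isomorphism
${\rm Pic}^2C_1\to{\rm Pic}^2C_3$ matching the theta divisors. By Torelli's
theorem we may identify $C_3$ with $C_1$ so that its linear part is $\pm1$. No
non-trivial translation preserves a theta divisor, so the isomorphism is
$D\mapsto D$ or $D\mapsto K-D$. The first case is excluded by (\ref{phi}), and so
is the second if $C_1$ is hyperelliptic. This leaves the plane quartic.

Suppose $g=2$. Then $\Phi$ matches the exceptional curves, and comes from an
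isomorphism $\chi:J_1\to J_3$ of the Jacobians. By (\ref{phi}),
$\Theta_1\cdot\chi^*\Theta_3=3$. So the principal polarisation $\chi^*\Theta_3$
corresponds to a Rosati-invariant endomorphism $\varepsilon$ of $J_1$ with
$\varepsilon^2-3\varepsilon+1=0$ \cite[\S5.2]{BL}. Put $\psi=1-\varepsilon$. Then
$\psi^2=\varepsilon=1-\psi$, so $\psi^*\Theta_1\equiv\chi^*\Theta_3$. By
Torelli's theorem, the polarised isomorphism $\chi\psi^{-1}$ comes from an
isomorphism $C_1\simeq C_3$. After this identification $\Phi=\Psi$. The map
$(u_1,u_2,u_3):Y\to X$ is finite of degree one, hence an isomorphism because $X$
is normal. The involutions of the three coordinate projections transform
$U_0,U_1,U_2$ into $\iota U_4,U_3,U_5$ respectively. So all six fibrations of
$\W$ are among the $u_i$, and $d=6$.
\end{proof}

\subsection{Application to the characterisation of a dilogarithm of genus two}

Since $V\perp V'$, we have $\int_C\omega\wedge\overline{\omega'}=0$. So there is
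a smooth function $G$ on $C$, unique up to a constant, such that
$$\partial\bar\partial G=\omega\wedge\overline{\omega'},\qquad\text{and then}\qquad
\partial\bar\partial\,\overline G=\omega'\wedge\overline\omega .$$
The Laplacian of the Bloch--Wigner function is built in a similar way from
$d\log x$ and $d\log(1-x)$. If we write $C$ as $y^2=f(x)$ with $\omega=dx/y$ and
$\omega'=x\,dx/y$, then $G$ depends only on $x$. With $dA$ the Lebesgue measure,
$$G(x)=\frac1\pi\int_{\CC}\log|x-t|^2\,\frac{\bar t}{|f(t)|}\,dA(t)+{\rm const}.$$

\begin{prop}\label{six}
For exactly one choice of the constant, $G$ satisfies $(\mathcal G)$.
\end{prop}

\begin{proof}
The vector $(U_i^*\omega)_i$ takes its values in $L$, and
$(U_i^*\overline{\omega'})_i$ takes its values in $\overline{L'}=L'$. By Lemma
\ref{lin}(a), $\partial\bar\partial\sum G(U_i)=0$ on a desingularisation of $X$.
A pluriharmonic function on a compact connected manifold is constant.
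\end{proof}

Bloch \cite{Bl} showed that Abel's equation characterises $D$. We prove the
corresponding result for $G$. As in Pirio's treatment of the trilogarithm
\cite{Pi}, we first establish regularity and then use the list of holomorphic
solutions.

\begin{prop}\label{char}
Let $H_0,\dots,H_5:C\to\CC$ be integrable functions such that $\sum H_i(U_i)=0$
almost everywhere on $X$. Then there are constants $a,b,c_i$, with $\sum c_i=0$,
such that $H_i=aG+b\overline G+c_i$ almost everywhere.
\end{prop}

\begin{proof}
\emph{Regularity.} We work near a point $p\in X^*$. Let $u_i$ be a coordinate on
$C$ at $U_i(p)$, also viewed as a function on $X$. For $n\geq1$, let $h_{i,n}$ be
the pull-back of the distribution $\partial^nH_i/\partial u_i^n$ by the
submersion $U_i$. Then $\partial h_{i,n}=h_{i,n+1}\,du_i$.

Apply to the equation all holomorphic derivatives of order $n$. This expresses
$\sum_ih_{i,n}(du_i)^n$ as a linear combination, with holomorphic coefficients,
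of the $h_{j,l}$ with $1\le l<n$. The six powers $(du_i)^n$ span
$\Sym^n\Omega^1_X$ for $n\le5$, and they form a basis for $n=5$. So the equations
with $n\le4$ say that $h=(h_{i,n})_{n\le4}$ is a distribution section of a
holomorphic vector bundle of rank
$$24-(2+3+4+5)=10 .$$
The equations with $n=5$ give a system $\partial h=\Gamma h$, where $\Gamma$ is a
matrix of holomorphic 1-forms.

The jets $h^1,\dots,h^{10}$ of a basis of $\A$ satisfy the same equations. A
holomorphic solution of the system which vanishes at one point is zero, so these
jets form a frame of the bundle. Therefore $h=\sum g_\nu h^\nu$ with
$\partial g_\nu=0$, and the $g_\nu$ are antiholomorphic functions. In other words,
there is an antiholomorphic map $g$ from a neighbourhood of $p$ to $\A$ such
that, at the point $U_i(q)$, the form $\partial H_i$ agrees with the $i$-th
component of $g(q)$.

\emph{Determination of $g$.} Let $v_i$ be a non-vanishing holomorphic vector
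field tangent to the fibres of $U_i$. Since $\bar v_ih_{i,1}=0$, we have
$$\sum_\nu(\bar v_ig_\nu)(q)\;h^\nu_{i,1}(q')=0$$
for $q=q'$. The left side is antiholomorphic in $q$ and holomorphic in $q'$, so
it vanishes identically. Thus the $i$-th component of $\bar v_ig$ is zero, and
$\bar v_ig$ takes its values in $\A^1$ by Proposition \ref{basis}. As this holds
for every $i$, the map $g$ is constant modulo $\A^1$:
$$g=g^0+(t'_i\,\omega+t_i\,\omega')_i,\qquad g^0\in\A .$$
Here $t$ and $t'$ are antiholomorphic maps to $L$ and $L'$, and the coordinates
$t_i,t'_i$ depend only on $U_i$.

The holomorphic map $\bar t$ also takes its values in $L$. So
$(r_i\,d\bar t_i)_i$ is an abelian relation for every $r\in L'$. It lies in
$\A^1$ when $r$ has a zero coordinate. Such vectors span $L'$, so it lies in
$\A^1$ for all $r\in L'$. Hence $d\bar t_i=p_i\omega+q_i\omega'$ with constant
coefficients, where ${\rm diag}(p_i)$ maps $L'$ into $L'$ and ${\rm diag}(q_i)$
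maps $L'$ into $L$. By Lemma \ref{lin}(c), $dt_i=b\,\overline\omega$ for a
constant $b$ independent of $i$. In the same way $dt'_i=a\,\overline{\omega'}$.
Consequently, near $U_i(p)$,
$$\partial\bar\partial H_i=a\,\omega\wedge\overline{\omega'}
+b\,\omega'\wedge\overline\omega .$$

\emph{Conclusion.} The last formula determines $a$ and $b$. Since $X^*$ is
connected, they do not depend on $p$. By Proposition \ref{six} we may subtract
$aG+b\overline G$ from every $H_i$. Then $H_i$ is harmonic on $U_i(X^*)$, whose
complement in $C$ is finite. So $(\partial H_i)_i$ and
$(\partial\overline{H_i})_i$ are abelian relations. By Proposition \ref{basis},
their components extend holomorphically across the missing points. Thus $dH_i$
extends to a harmonic 1-form on $C$ with zero periods, and $H_i$ is constant.
\end{proof}

Taking the six functions equal, we obtain the last part of the Theorem.

\begin{coro}
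The real integrable solutions of the six-term equation $(\mathcal G)$ form a
plane, with basis ${\rm Re}\,G$ and ${\rm Im}\,G$.
\end{coro}

\begin{thebibliography}{MMMM}

\bibitem[Al-Pi]{AP} A. Albano, G. P. Pirola, {\em Dihedral monodromy and Xiao
fibrations}, Ann. Mat. Pura Appl. {\bf 195} (2016); arXiv:1406.6308.

\bibitem[Bi-La]{BL} C. Birkenhake, H. Lange, {\em Complex Abelian Varieties},
second edition, Springer, 2004.

\bibitem[Bla-Bo]{BB} W. Blaschke, G. Bol, {\em Geometrie der Gewebe}, Springer,
1938.

\bibitem[Blo]{Bl} S. Bloch, {\em Higher Regulators, Algebraic $K$-Theory, and
Zeta Functions of Elliptic Curves}, CRM Monograph Series {\bf 11}, AMS, 2000.

\bibitem[Ch-Gr]{CG} S. S. Chern, P. A. Griffiths, {\em Corrections and addenda to
our paper: Abel's theorem and webs}, Jahresber. Deutsch. Math.-Verein. {\bf 83}
(1981), 78--83.

\bibitem[DHS]{DHS} E. D'Hoker, M. Hidding, O. Schlotterer, {\em Constructing
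polylogarithms on higher-genus Riemann surfaces}, arXiv:2306.08644.

\bibitem[DH-Sc]{DS} E. D'Hoker, O. Schlotterer, {\em Fay identities for
polylogarithms on higher-genus Riemann surfaces}, arXiv:2407.11476.

\bibitem[FMP]{FMP} M. Falla Luza, D. Mar\'in, J. V. Pereira, {\em New exceptional
webs of arbitrarily large order and a characterization of pencils of conics},
arXiv:2612.29620.

\bibitem[Fa-Pe]{FP} G. Fazoli, J. V. Pereira, {\em Abelian relations are
Liouvillian}, arXiv:2609.21007.

\bibitem[Gee]{vdG} G. van der Geer, {\em Hilbert Modular Surfaces}, Springer,
1988.

\bibitem[Hum]{Hu} G. Humbert, {\em Sur les fonctions ab\'eliennes
singuli\`eres}, J. Math. Pures Appl. (5) {\bf 5} (1899).

\bibitem[MPP]{MPP} D. Mar\'in, J. V. Pereira, L. Pirio, {\em On planar webs with
infinitesimal automorphisms}, in {\em Inspired by S. S. Chern}, World Scientific,
2006.

\bibitem[McM]{Mc} C. T. McMullen, {\em Billiards and Teichm\"uller curves on
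Hilbert modular surfaces}, J. Amer. Math. Soc. {\bf 16} (2003), 857--885.

\bibitem[Mes]{Me} J.-F. Mestre, {\em Familles de courbes hyperelliptiques \`a
multiplications r\'eelles}, in {\em Arithmetic Algebraic Geometry}, Progr. Math.
{\bf 89}, Birkh\"auser, 1991.

\bibitem[Pe-Pi1]{PP1} J. V. Pereira, L. Pirio, {\em The classification of
exceptional CDQL webs on compact complex surfaces}, Int. Math. Res. Not. (2010).

\bibitem[Pe-Pi2]{PP2} J. V. Pereira, L. Pirio, {\em An Invitation to Web
Geometry}, Springer, 2015.

\bibitem[Pir]{Pi} L. Pirio, {\em Study of a functional equation associated to the
Kummer's equation of the trilogarithm. Applications}, arXiv:math/0206172.

\bibitem[Pi-Tr]{PT} L. Pirio, J.-M. Tr\'epreau, {\em Tissus plans exceptionnels
et fonctions th\^eta}, Ann. Inst. Fourier {\bf 55} (2005).

\end{thebibliography}
\end{document}
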